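\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Cor}{Corollary}[section]

\def\rit{{\mathbb R}}
\def\cit{{\mathbb C}}
\def\qit{{\mathbb Q}}
\def\zit{{\mathbb Z}}
\def\pit{{\mathbb P}}
\def\fit{{\mathbb F}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cH{{\mathcal H}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\cW{{\mathcal W}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\cZ{{\mathcal Z}}
\def\nr{{\mathrm{nr}}}
\def\Kb{{\overline{K}}}
\def\Qb{{\overline{\qit}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dv}{div}

\title{Unramified cohomology mod $\ell$ of the square of a surface}
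\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the square of any K3 surface over $\qit$ has infinite geometric unramified cohomology, and an infinite higher Chow group, modulo every prime. The same holds for every non-isotrivial elliptic surface over $\qit$ with $p_g>0$. We also give a fourfold over $\Qb$ for which $CH^3(-,1)\otimes\qit_\ell/\zit_\ell$ has infinite corank for all $\ell$.
\end{abstract}
\maketitle

\section{Introduction}

Schoen \cite{S} discovered that the Chow group mod $\ell$ of a smooth projective variety over $\Qb$ can be infinite. Rosenschon--Srinivas \cite{RS} and Totaro \cite{T} treated very general abelian threefolds, Diaz \cite{D} treated products of very general elliptic curves, and Scavia \cite{Sca} obtained almost all primes over $\Qb$. By Bloch--Ogus theory, $CH^2/\ell$ is infinite exactly when the unramified cohomology group $H^3_\nr(-,\zit/\ell)$ is. These results, and the further examples in \cite{Schr} and \cite{AZ}, begin with infinitely many cycles on a threefold with trivial canonical bundle and detect them by the Abel--Jacobi map.

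We use a different source of classes, the graph of Frobenius at infinitely many primes. It needs no odd cohomology and no genericity, and it is not confined to trivial canonical bundle.

\begin{Thm}\label{1}
Let $S$ be a smooth complex projective surface which is either a K3 surface, or an elliptic surface with non-constant $j$-invariant and $p_g>0$. Let $\ell$ be any prime.
\begin{enumerate}[label=(\alph*)]
\item If $S$ is defined over $\rit$ (for instance over $\qit$), then
\[ H^4_\nr(S\times S,\zit/\ell)\quad\text{and}\quad CH^3(S\times S,1;\zit/\ell) \]
are infinite. If moreover $S$ is a K3 surface, the same holds with the Hilbert scheme $S^{[m]}$ in place of $S\times S$, for all $m\geq 2$.
\item In general, the two groups are infinite for at least one of $S\times S$ and $S\times\overline S$, where $\overline S$ is the complex conjugate surface.
\end{enumerate}
\end{Thm}

\noindent The higher Chow group $CH^3(X,1;\zit/\ell)$ is an extension of $CH^3(X)[\ell]$ by $CH^3(X,1)/\ell$, so one of these two groups is infinite. We do not decide which in general. For modular surfaces we can say more.

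\begin{Thm}\label{2}
Let $S$ be the elliptic modular surface over $X_1(N)$, where $N\geq 7$. Then
\[ CH^3((S\times S)_\Qb,1)\otimes\qit_\ell/\zit_\ell \]
has infinite corank for every prime $\ell$.
\end{Thm}

\noindent Colliot-Th\'el\`ene and Schreieder \cite[Question 1.7]{CTS} ask whether $H^i_M(X,\zit(n))\otimes\qit_\ell/\zit_\ell$ vanishes for $i\neq 2n$ when $X$ is smooth and projective over a separably closed field, and they show that it does for $i\leq n+1$. Theorem \ref{2} shows that in the first remaining bidegree, $(i,n)=(5,3)$, this group can have infinite corank already over $\Qb$.

For surfaces of general type we do not prove the analogue of Theorem \ref{1}. We prove the following alternative.

\begin{Thm}\label{3}
Let $S$ be any smooth projective surface with $p_g>0$ over a number field with a real place, and let $\cS\to U$ be a smooth projective model over a dense open subset of the spectrum of the ring of integers. For every prime $\ell$, at least one of the groups
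\[ H^4_\nr((S\times S)_\Qb,\zit/\ell),\qquad CH^3(\cS\times_U\cS)/\ell \]
is infinite.
\end{Thm}

\noindent The motivic form of Bass's conjecture (see \cite{Kah}) predicts that the second group is finite. It therefore forces the first to be infinite for all such surfaces.

Here is the strategy. The graph of Frobenius is a cycle in the fiber over $p$ of a model of $S\times S$. We show that if it is divisible by $\ell^r$ on the model, locally at $p$, then its class $\gamma$ lies in $(\sigma-1)H^4_\nr$ for an element $\sigma$ of the inertia group at $p$. Using $\ell$-adic Hodge theory, we find a single $r$ and infinitely many $p$ for which $\gamma$ is nonzero in $H^4_\nr$ mod $\ell^r$. So $H^4_\nr$ is a Galois module ramified at infinitely many primes, and it cannot be finite.

The divisibility comes from Hecke correspondences. The idea of relating them to the graph of Frobenius by means of a modular unit is due to Flach \cite{F} and Mildenhall \cite{M}, and Weston \cite{W} carried it over to Kuga--Sato varieties. The cycles in Theorem \ref{2} are of this kind. An arbitrary cover of a modular curve need not have enough units. The main point in the proof of Theorem \ref{1} is that suitable functions exist modulo $\ell^r$-th powers after strict henselization at $p$. The use of such local relations mod $\ell^r$ was suggested by \cite{AS} and \cite{SS}. The non-vanishing of $\gamma$ is a variant of the theorem of Bloch--Esnault \cite{BE} and of its extension by Farb--Kisin--Wolfson \cite{FKW}.

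\section{Construction of the main relation}\label{construction}

We first fix notation. For a smooth variety $X$ over a field, $H^i_\nr(X,-)=H^0(X,\cH^i(-))$ is the group of classes at the generic points with no residue along any divisor of $X$. It is unchanged on removing a closed subset of codimension $\geq 2$. Varieties are not assumed to be geometrically connected.

Let $K$ be a finitely generated field of characteristic $0$ and let $G$ be its absolute Galois group. Let $U=\Spec R$ be integral and smooth over $\zit[1/\ell]$, with function field $K$. We will shrink $U$ freely, and we use script letters for models over $U$.

Suppose $x\in U$ has residue field $\fit_p$. Sending \'etale coordinates at $x$ to algebraically independent elements of $p\zit_p$ gives an injection $R\to\zit_p$ which lifts $x$. Let $O\subset\Kb$ be a strict henselization of $K\cap\zit_p$, and let $F$ be its fraction field. We call such an $O$ a {\em place of $U$}. It is an excellent discrete valuation ring with uniformizer $p$ and residue field $\overline{\fit}_p$, and a subscript $0$ will denote the special fiber of an $O$-scheme. A place determines a geometric Frobenius element $g_O\in\pi_1(U)$. By the Chebotarev theorem \cite[Chapter 9]{Se2}, the elements $g_O$ are dense in $\pi_1(U)$.

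Let $Y$ be a smooth projective surface over $K$, with a smooth projective model over $U$, and put $X=Y\times Y$. For a place $O$, the special fiber $Y_0$ is defined over $\fit_p$. We let
\[ \Gamma_O\in CH^2(X_0) \]
be the graph of its Frobenius endomorphism. We also view $\Gamma_O$ as a cycle of codimension $3$ on $\cX_O$.

For the rest of this section we make a particular choice of $Y$. Let $M=X_1(N)$ with $N\geq 5$, let $D$ be a smooth projective curve over $K$, and let $j:D\to M_K$ be finite of degree $d$. A superscript $\circ$ will mean that everything lying over the cusps has been removed. Let $Y\to D$ be a smooth projective surface such that $Y^\circ\to D^\circ$ is the pullback of the universal elliptic curve, and put
\[ B=Y\setminus Y^\circ,\qquad X'=X\setminus(B\times B). \]
Shrink $U$ so that $N\cdot d!$ is invertible, these data extend with $\cD$ and $\cY$ smooth and projective, and $j:\cD\to\cM$ is finite, flat, and \'etale outside a divisor which contains the cusps and is \'etale over $U$. By Abhyankar's lemma, $j$ is \'etale locally of the form $x\mapsto x^e$ with $e\leq d$.

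\begin{Prop}\label{relation}
For every place $O$ of $U$ and every $n$ prime to $p$, the cycle $(d!)^2\,\Gamma_O$ is divisible by $n$ in $CH^3(\cX'_O)$.
\end{Prop}

We work over $O$ until the end of the section. Let $\cT$ be the modular curve of level $\Gamma_1(N)\cap\Gamma_0(p)$. Over $\cT^\circ$ there is a universal isogeny $\phi$ of degree $p$. Its source and target define finite flat maps $\alpha,\beta:\cT\to\cM$, and under either map the preimage of the cusps is the set of cusps. We recall the following facts from \cite{DR} and \cite[Chapter 13]{KM}.
\begin{itemize}
\item $\cT$ is regular, and its cusps are disjoint sections in the smooth locus.
\item $\cT_0$ is the union of two copies of $M_0$, which cross transversally at the supersingular points.
\item On the first copy, $\phi$ is the relative Frobenius, $\alpha$ is the identity and $\beta$ is the Frobenius. On the second, $\beta$ is an isomorphism and $\alpha$ is purely inseparable of degree $p$.
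\end{itemize}
Moreover, at an ordinary point of the first copy, $\alpha$ is \'etale and $\beta\circ\alpha^{-1}$ is given by $q\mapsto q^p$ in Serre--Tate coordinates \cite{Ka}.

Consider the relative curve
\[ \cC=\cD\times_{\cM,\alpha}\cT\times_{\beta,\cM}\cD. \]
It is finite, flat and generically \'etale over $\cT$, and hence reduced. Since $j$ commutes with the Frobenius $\mathrm{Fr}$, the special fiber of $\cC$ contains the curve
\[ \Delta=\{(x,j(x),\mathrm{Fr}(x))\ |\ x\in D_0\}, \]
which lies over the first copy of $M_0$.

\begin{Lem}\label{model}
There are a regular projective $O$-scheme $\cZ$, a birational morphism $\rho:\cZ\to\cC$, and a divisor $V$ supported on the special fiber of $\cZ$, such that:
\begin{enumerate}[label=(\alph*)]
\item\label{cusp} every component of the special fiber which is not contracted by $\rho$ meets a section of $\cZ$ lying over a cusp;
\item\label{degree} $\rho_*V=(d!)^2\Delta$, and $V$ has degree $0$ on every curve contracted by $\rho$.
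\end{enumerate}
\end{Lem}

\begin{proof}
Near a cusp, $\cC\to\cT$ is a tame cover branched only along the cuspidal section. By Abhyankar's lemma the normalization of $\cC$ is smooth there, and the reduced preimage of the cusp is a union of sections. Let $\cZ$ be a resolution of the normalization which is an isomorphism over the regular locus \cite{Li}. A component which is not contracted maps onto a component of $\cT_0$, so it contains a point over a cusp. This gives \ref{cusp}, which will not be affected by the further blow-ups below.

Statement \ref{degree} is local over the points $P=(x_0,j(x_0),\mathrm{Fr}(x_0))$ of $\Delta^\circ$. Let $\hat A$ be the completed local ring of $\cC$ at $P$, let $\hat\cZ=\cZ\times_\cC\Spec\hat A$, and let $e$ be the ramification index of $j$ at $x_0$. It suffices to find a divisor on $\hat\cZ$ of the form
\begin{equation}\label{want} e^2\Delta+(\text{contracted curves}) \end{equation}
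which has degree $0$ on each contracted curve. If $\hat A$ is regular, the pullback of $e^2\Delta$ will do.

Let $\hat O$ be the completion of $O$. Choose formal coordinates $x$ on $\cD$ at $x_0$ and $s$ on $\cM$ at $j(x_0)$ with $s=x^e$. Conjugating by the Frobenius automorphism of $\hat O$ gives coordinates $y$ at $\mathrm{Fr}(x_0)$ and $s'=y^e$ at its image, with $\mathrm{Fr}^*y=x^p$ on the special fiber.

If $j(x_0)$ is supersingular, the description of $\cT_0$ shows that $\alpha^*s$ and $\beta^*s'$ form a regular system of parameters on $\cT$. The ring $\hat A$ is obtained by adjoining their $e$-th roots, so it is regular.

If $j(x_0)$ is ordinary, then $\beta\circ\alpha^{-1}$ has the form $s'=s^p+p\,\delta(s)$ with $\delta\in\hat O[[s]]$. Its derivative is $p$ times a unit, by the Serre--Tate description, so $\delta'(0)$ is a unit. For $\zeta^e=1$ put $w_\zeta=y-\zeta x^p$. Then
\[ \hat A=\hat O[[x,y]]\Big/\Big(\prod_\zeta w_\zeta-p\,\delta(x^e)\Big). \]
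This is regular if $e=1$ or if $\delta(0)$ is a unit. In the remaining case, $e\geq 2$ and $\delta(s)=(s-c)u(s)$ with $c\in p\hat O$ and $u$ a unit. Thus
\begin{equation}\label{product} \prod_\zeta w_\zeta=p\,(x^e-c)\,u(x^e). \end{equation}
The special fiber has $e$ branches $\Delta_\zeta=\{p=w_\zeta=0\}$, and $\Delta_1=\Delta$. Along $\Delta_\zeta$, both $p$ and $w_\zeta$ vanish to order $1$, while $x$ and the other $w_{\zeta'}$ do not vanish.

Suppose first that $c=0$. Then $y/x$ is integral over $\hat A$. So the functions $w_\zeta/x$ are regular on $\hat\cZ$, and their product is $p$ times a unit. Hence $e^2\dv(w_1/x)$ is a divisor as in (\ref{want}).

Suppose now that $c\neq 0$. After blowing up closed points of $\cZ$ over $P$, each ideal $(w_\zeta^e,c^p)$ is invertible on $\hat\cZ$. Let $V_\zeta$ be the divisor it defines. Since $p>e$, we have $V_\zeta=e\Delta_\zeta+(\text{contracted curves})$. We claim that for each contracted curve $Z$, the number $V_\zeta\cdot Z$ is independent of $\zeta$. Granting this, the divisor
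\[ eV_1-\sum_\zeta V_\zeta+e\dv(p) \]
is as in (\ref{want}).

To prove the claim, note that $-V_\zeta\cdot Z$ is the degree of the map $Z\to\pit^1$ defined by $w_\zeta^e/c^p$. Let $v$ be the valuation of $Z$, normalized by $v(p)=1$, so that $v(c)\geq 1$. If $v(w_\zeta)<p\,v(c)/e$ for all $\zeta$, all these maps are constant. So assume that $v(w_\zeta)\geq p\,v(c)/e$ for one $\zeta$, and put $a=\min(e\,v(x),v(c))$. For $\zeta'\neq\zeta$ we have $w_{\zeta'}=w_\zeta+(\zeta-\zeta')x^p$, whence $v(w_{\zeta'})\geq pa/e$. By (\ref{product}),
\[ 1+v(x^e-c)\ \geq\ \frac{p}{e}\,v(c)+(e-1)\frac{p}{e}\,a\ >\ 1+a. \]
Thus $v(x^e-c)>a$, which means that $x^e/c$ restricts to $1$ on $Z$. It follows that $z=y/x^p$ restricts to a rational function on $Z$, and that $w_{\zeta'}^e/c^p$ restricts to $(z-\zeta')^e$ for every $\zeta'$. The degree of this function does not depend on $\zeta'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{relation}]
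A section of $\cZ$ meets exactly one component of the special fiber, with multiplicity $1$. By the lemma, we may therefore add to $V$ a combination of cuspidal sections so that the result has degree $0$ on every component. By Kummer theory and proper base change, the degrees give an injection
\[ \Pic(\cZ)/n\hookrightarrow H^2(\cZ,\mu_n)\cong H^2(\cZ_0,\mu_n)\cong\bigoplus_{\text{components}}\zit/n. \]
So $V$ is divisible by $n$ in $\Pic(\cZ^\circ)$. Pushing forward, we see that $(d!)^2\Delta^\circ$ is divisible by $n$ in the Chow group of $\cC^\circ$.

Let $\mathcal E\to\cC^\circ$ be the source of the isogeny $\phi$. The graph of $\phi$ is a morphism $\mathcal E\to\cX'$. It is proper, because $\cC^\circ$ is finite over the complement of $(\text{cusps})\times(\text{cusps})$ in $\cD\times\cD$. Over $\Delta^\circ$ the isogeny is the relative Frobenius, so the preimage of $\Delta^\circ$ in $\mathcal E$ maps isomorphically onto $\Gamma_O\cap\cX'$. Pulling back to $\mathcal E$ and pushing forward to $\cX'$ gives the result.
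\end{proof}

\section{Ramification in unramified cohomology}\label{ramification}

In this section $X'$ may be any smooth quasi-projective variety over $K$. Fix $n=\ell^r$ and put $\Lambda=\zit/n$. By generic base change \cite[Th.\ finitude, 1.9]{SGA}, we may shrink $U$ so that for every place the restriction maps
\begin{equation}\label{base-change} H^i(X'_0,\Lambda(m))\leftarrow H^i(\cX'_O,\Lambda(m))\to H^i(X'_\Kb,\Lambda(m)) \end{equation}
are isomorphisms. A cycle $\Gamma$ of codimension $2$ on $X'_0$ thus has a class $\gamma$ in $H^4(\cX'_O,\Lambda(2))$, and we use the same letter for its restrictions. Let $G_F\subset G$ be the absolute Galois group of $F$, and let $\kappa:G_F\to\Lambda(1)$ be the Kummer character of $p$. It is surjective.

\begin{Prop}\label{inertia}
After shrinking $U$, the following holds for every place $O$. If $\Gamma$ is divisible by $n$ in $CH^3(\cX'_O)$, then the cocycle $\sigma\mapsto\kappa(\sigma)\otimes\gamma$ is trivial in
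\[ H^1(G_F,H^4_\nr(X'_\Kb,\Lambda(3))). \]
\end{Prop}

\begin{proof}
Let $N^2\subset H^5(X'_\Kb,\Lambda(3))$ be the finite group of classes supported in codimension $2$. Choose a finite Galois extension $K'/K$ and a closed subset $W_1\subset X'$ of codimension $\geq 2$ such that each element of $N^2$ comes from a class on $X'_{K'}$ which vanishes off $W_1$. Shrink $U$ so that its normalization $U'$ in $K'$ is \'etale over $U$ and these classes extend to $\cX'_{U'}$. Every place factors through $U'$. By (\ref{base-change}), we obtain:
\begin{itemize}
\item[$(*)$] a class in $H^5(\cX'_O,\Lambda(3))$ whose restriction to $X'_\Kb$ lies in $N^2$ vanishes on $(X'\setminus W_1)_F$.
\end{itemize}

Now write $\Gamma=nZ+\sum\dv(f_i)$, where the $f_i$ are rational functions on integral closed subschemes of codimension $2$ in $\cX'_O$. Let $\cW$ be the union of these subschemes and the supports of $Z$ and $\Gamma$. Its generic fiber $W$ has codimension $\geq 2$ in $X'_F$. The cycle class with supports in $\cW$ factors through rational equivalence on $\cW$ (see \cite[\S 1]{SS}). So the class of $\Gamma$ is killed by the second map in the exact sequence
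\[ H^5_W(X'_F,\Lambda(3))\to H^6_{\cW_0}(\cX'_O,\Lambda(3))\to H^6_{\cW}(\cX'_O,\Lambda(3)). \]
We obtain a class $\xi\in H^5(X'_F,\Lambda(3))$ which vanishes off $W$ and has residue $\gamma\in H^4(X'_0,\Lambda(2))$.

We normalize the sign of the residue so that $\kappa\cup\gamma$ also has residue $\gamma$. Then $\xi-\kappa\cup\gamma$ extends to $\cX'_O$. Over $\Kb$ this difference equals $\xi$, which lies in $N^2$. By $(*)$, the class $\kappa\cup\gamma$ vanishes on $X''=X'_F\setminus(W\cup W_1)$.

Since $G_F$ has $\ell$-cohomological dimension $1$, the Hochschild--Serre spectral sequence gives an injection
\[ H^1(G_F,H^4(X''_\Kb,\Lambda(3)))\hookrightarrow H^5(X'',\Lambda(3)), \]
which sends $\kappa\otimes\gamma$ to $\pm\kappa\cup\gamma$. Hence $\kappa\otimes\gamma$ is trivial in the group on the left. The complement of $X''$ has codimension $\geq 2$, so restriction to the generic points is an equivariant map $H^4(X''_\Kb,\Lambda(3))\to H^4_\nr(X'_\Kb,\Lambda(3))$. The proposition follows.
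\end{proof}

\begin{Cor}\label{finite}
Let $\theta:H^4_\nr(X'_\Kb,\Lambda(2))\to Q$ be a homomorphism to a finite discrete $\Lambda[G]$-module. After shrinking $U$, we have $\theta(\gamma)=0$ for every place $O$ and every $\Gamma$ which is divisible by $n$ in $CH^3(\cX'_O)$.
\end{Cor}

\begin{proof}
Shrink $U$ so that $G$ acts on $Q$ through $\pi_1(U)$. Then $G_F$ acts trivially on $Q(1)$, so the homomorphism $\kappa\otimes\theta(\gamma)$ is zero by the proposition. As $\kappa$ is surjective, $\theta(\gamma)=0$.
\end{proof}

\section{Nontriviality of the Frobenius class}

Let $C$ be the completion of $\Qb_\ell$. Fix an embedding $\Kb\subset\Qb_\ell$; it carries $K$ into a finite extension $L$ of $\qit_\ell$. For a smooth projective variety $V$ over $K$, we have the Hodge--Tate decomposition
\[ H^i(V_\Kb,\qit_\ell)\otimes C\cong\bigoplus_b H^{i-b}(V,\Omega^b)\otimes_K C(-b), \]
and we say that $C(-b)$ has weight $b$. Let
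\[ h:H^4(V_\Kb,\qit_\ell)\to H^0(V_C,\Omega^4)(-4) \]
be the projection onto the part of weight $4$. It commutes with pullback. If a subspace is stable under $G_L$ and the weight $4$ occurs in it, then $h$ is nonzero on that subspace. We use the same letter for the Tate twists of $h$. The following is proved in the appendix.

\begin{Prop}\label{coniveau}
There is a norm on $H^0(V_C,\Omega^4)(-4)$ with the following property. If $\omega\in H^4(V_\Kb,\zit_\ell)$ maps to $0$ in $H^4_\nr(V_\Kb,\zit/\ell^r)$, then $\|h(\omega)\|\leq\ell^{-r}$.
\end{Prop}

\noindent In particular, $h$ kills every class which vanishes on a dense open subset.

For a smooth projective surface $S$ over $K$, the action of correspondences gives an isomorphism
\[ H^4((S\times S)_\Kb,\qit_\ell(2))\cong\bigoplus_i\End H^i(S_\Kb,\qit_\ell). \]
For $g\in G$, let $c_S(g)$ be the class which acts as $g$. The map $c_S$ is continuous and factors through $\pi_1(U)$. We choose the convention for the action so that the class of the graph of Frobenius at a place $O$ is $c_S(g_O)$.

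\begin{Lem}\label{nonzero}
Suppose that $K\subset\rit$ and $H^0(S,\Omega^2)\neq 0$. Then $h(c_S(g))\neq 0$ for some $g\in G$.
\end{Lem}

\begin{proof}
Put $H=H^2(S_\Kb,\qit_\ell)$. Choose a finite extension $E$ of $\qit_\ell$ over which the composition factors of the $G$-module $H$ are absolutely irreducible, and enlarge $L$ to contain $E$. By the weights of an $E$-representation $P$ we mean those of $P\otimes_EC$. Some composition factor $P$ has the weight $2$. We claim that it also has the weight $0$.

Let $k$ be the algebraic closure of $\qit$ in $K$. The kernel of $\pi_1(U_\qit)^{ab}\to G_k^{ab}$ is finite by \cite[Theorem 1]{KL}. So a power $\chi$ of $\det P$ is a character of $G_k$. It is Hodge--Tate at every place $v$ above $\ell$, because $K$ embeds over $k$ in a finite extension of $k_v$. Hence $\chi$ comes from an algebraic Hecke character \cite[Chapter III]{Se1}. Since $k$ has a real place, $\chi$ is a power of the cyclotomic character times a character of finite order. The eigenvalues of $g_O$ on $H$ have absolute value $p$, so $\det P$ differs from $E(-\dim P)$ by a character of finite order. Thus the weights of $P$ lie in $\{0,1,2\}$ and have average $1$. This proves the claim.

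Let $A\subset\End H$ be the span of the image of $G$. It is stable under conjugation by $G$. By Burnside's theorem, the equivariant map $A\otimes E\to\End_EP$ is surjective. By the claim, the weight $2$ occurs in $\End_EP$, and hence in $A$. Now $\End H=H\otimes H(2)$, so the weight $4$ occurs in $A(-2)\subset H\otimes H$, and $h(A)\neq 0$. The weight $4$ does not occur in the other K\"unneth components, so $h$ vanishes on them. The lemma follows.
\end{proof}

\section{Proofs of the theorems}

\begin{Prop}\label{criterion}
Let $Y$ be a smooth projective surface over $K$, let $X=Y\times Y$, and let $X'\subset X$ be open with complement of codimension $\geq 2$. Let $V$ be smooth and projective over $K$, and let $\Theta\in CH^4(X\times V)$. Assume:
\begin{enumerate}[label=(\roman*)]
\item\label{h1} there is an integer $\lambda\geq 1$ such that for every $r$, after shrinking $U$, the cycle $\lambda\Gamma_O$ is divisible by $\ell^r$ in $CH^3(\cX'_O)$ for all places $O$;
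\item\label{h2} $h(\Theta_*c_Y(g))\neq 0$ for some $g\in G$.
\end{enumerate}
Then $H^4_\nr(V_\Kb,\zit/\ell)$ is infinite.
\end{Prop}

\begin{proof}
Correspondences act on unramified cohomology, compatibly with their action on \'etale cohomology \cite[Appendix]{CTV}. Let $t$ be the order of the torsion subgroup of $H^4(X_\Kb,\zit_\ell(2))$, and let $I$ be the quotient by this subgroup. The lattice $I$ contains every $c_Y(g_O)$, so by density it contains $c_Y(g)$. Let $\omega$ be an integral class lifting $c_Y(g)$. By \ref{h2} and Proposition \ref{coniveau}, there is an $r$ for which
\begin{equation}\label{survives} t\lambda\,\Theta_*\omega\neq 0\quad\text{in}\quad Q:=H^4_\nr(V_\Kb,\zit/\ell^r(2)). \end{equation}

Suppose that $H^4_\nr(V_\Kb,\zit/\ell)$ is finite. By the norm residue theorem \cite{V}, the sequences of Zariski sheaves
\[ 0\to\cH^4(\zit/\ell^{i})\to\cH^4(\zit/\ell^{i+1})\to\cH^4(\zit/\ell) \]
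on $V_\Kb$ are exact, so $Q$ is finite. Apply Corollary \ref{finite} to
\[ \Theta_*:H^4_\nr(X'_\Kb,\zit/\ell^r(2))=H^4_\nr(X_\Kb,\zit/\ell^r(2))\to Q. \]
By \ref{h1}, after shrinking $U$, the class $\gamma_O$ of $\Gamma_O$ satisfies $\lambda\Theta_*\gamma_O=0$ in $Q$ for every place $O$. By the Chebotarev theorem we can choose $O$ with $c_Y(g_O)\equiv c_Y(g)$ modulo $\ell^rI$. Then $t\gamma_O\equiv t\omega$ modulo $\ell^r$, which contradicts (\ref{survives}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{1}]
By a theorem of Chen and Gounelas \cite{CG}, every complex projective K3 surface contains a non-isotrivial family of curves of geometric genus $1$. So in either case $S$ is dominated by a non-isotrivial genus one fibration. After a finite base change, the generic fiber has an origin and a point of order $5$. Thus there is a dominant rational map $Y\dashrightarrow S$, where $Y$ is a complex surface of the kind considered in \S\ref{construction}, with $N=5$.

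Choose a finitely generated field $K_1\subset\cit$ over which all of this is defined, which contains $\sqrt{-1}$ and is stable under complex conjugation. Put $K=K_1\cap\rit$, and regard the $K_1$-schemes $Y$ and $D$ as $K$-schemes. In case (a), we take $K_1$ so large that $S$ has a model over $K$ which is dominated by $Y$. In case (b), we regard the $K_1$-model of $S$ as a $K$-scheme; its base change to $\cit$ is $S\sqcup\overline S$. In both cases we keep the letter $S$ for the resulting $K$-scheme.

We apply Proposition \ref{criterion} with $V=S\times S$. Hypothesis \ref{h1} is Proposition \ref{relation}. Let $\Pi$ be the graph of $Y\dashrightarrow S$, and put $\Theta=\Pi\times\Pi$. The endomorphism $\Pi_*\Pi^*-\deg\Pi$ of $H^2(S_\Kb,\qit_\ell)$ takes values in the span of divisor classes. Hence
\[ h(\Theta_*c_Y(g))=\deg\Pi\cdot h(c_S(g)), \]
and \ref{h2} follows from Lemma \ref{nonzero}.

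If $S$ is a K3 surface as in (a), we may also take $V=S^{[m]}$ and compose $\Theta$ with the correspondence $S\times S\leftarrow S^m\dashrightarrow S^{[m]}$. Pull the resulting class back to a resolution of $S^m\dashrightarrow S^{[m]}$. On a dense open subset it agrees with the sum of the translates of $pr_{12}^*\Theta_*c_Y(g)$ under the symmetric group. Its image under $h$ is therefore a nonzero multiple of $\sum_{i<i'}pr_i^*\tau\wedge pr_{i'}^*\tau$, where $\tau$ is the $2$-form of $S$. So \ref{h2} holds here as well.

Thus $H^4_\nr(V_\Kb,\zit/\ell)$ is infinite, and by rigidity \cite[Theorem 4.4.1]{CT} so is $H^4_\nr(V_\cit,\zit/\ell)$. In case (b), each component of $V_\cit$ is isomorphic as a scheme to one of the two products in the statement. Finally, by \cite{V} and \cite{GL}, the motivic complex $\zit/\ell(3)$ is the truncation in degrees $\leq 3$ of the direct image of $\mu_\ell^{\otimes 3}$ on the Zariski site. For a smooth complex variety $V$ this gives an exact sequence
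\[ H^4(V,\mu_\ell^{\otimes 3})\to H^4_\nr(V,\mu_\ell^{\otimes 3})\to CH^3(V,1;\zit/\ell). \]
The first group is finite, so the last is infinite whenever the middle one is.
\end{proof}

\begin{proof}[Proof of Theorem \ref{2}]
We use \S\ref{construction} with $K=\qit$, $D=M=X_1(N)$ and $Y=S$. We have $p_g>0$, since there are nonzero cusp forms of weight $3$ on $\Gamma_1(N)$. Shrink $U$ so that the geometric components of $B$ specialize bijectively to those of each fiber of $\cB$. For each prime $p\in U$ fix a place over $p$, and write $\Gamma_p$ for the graph of Frobenius over $\fit_p$. By Lemma \ref{nonzero} and the Chebotarev theorem, the set $\mathcal P$ of primes with $h([\Gamma_p])\neq 0$ is infinite. We use the localization sequence \cite{Le}
\[ CH^3(X,1)\xrightarrow{(\partial_p)}\bigoplus_{p\in U}CH^2(\cX_{\fit_p})\to CH^3(\cX). \]

{\em Step 1: the cycles.} Consider the curve $\cT^\circ$ of level $\Gamma_1(N)\cap\Gamma_0(p)$ over $U$. The map induced by $\phi$ on invariant differentials vanishes to order $1$ along the first component of the fiber over $p$, and nowhere else. The discriminant trivializes the twelfth powers of both line bundles, so $12$ times this component is principal. As at the end of \S\ref{construction}, it follows that $12\Gamma_p=0$ in $CH^3(\cX')$. So $12\Gamma_p$ is rationally equivalent on $\cX$ to a cycle $b_p$ supported on $\cB\times\cB$.

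The components of $B$ are geometrically rational curves, so $CH_1(B\times B)$ is finitely generated. Hence the vectors $(a_p)\in\bigoplus_{\mathcal P}\zit$ for which $\sum a_pb_p$ vanishes in $CH_1(B\times B)$ form a group of infinite rank. For each such vector, the localization sequence gives $f\in CH^3(X,1)$ such that $\partial_pf-12a_p\Gamma_p$ is supported on $\cB\times\cB$ for all $p\in\mathcal P$. This difference is a combination of components of the fiber of $\cB\times\cB$. Its class is therefore algebraic on $X_\Qb$, and is killed by $h$. Thus
\begin{equation}\label{residues} h([\partial_pf])=12a_p\,h([\Gamma_p])\qquad(p\in\mathcal P). \end{equation}

{\em Step 2: if $f\in CH^3(X,1)$ becomes divisible by $n=\ell^r$ over $\Qb$, then $\|h([\partial_pf])\|\leq\ell^{-r}$ for all $p\in U$.} Write $f=nf'$ over $\Qb$. Choose a closed subset $W\subset X$ of codimension $2$, and lifts $\tilde f$ over $\qit$ and $\tilde f'$ over $\Qb$ with supports in $W$. Then $\tilde f-n\tilde f'$ is the boundary of an element of $CH^3((X\setminus W)_\Qb,2)$. Let $\eta\in H^4((X\setminus W)_\Qb,\Lambda(3))$ be its \'etale class \cite{GL}, where $\Lambda=\zit/n$. The group $CH^3(-,2)$ of a field is zero, so $\eta$ vanishes at the generic point. The boundary of $\eta$ is the class of $\tilde f$.

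Let $\xi\in H^5(X_F,\Lambda(3))$ be the class of $f$, and let $\gamma$ be the class of $\partial_pf$. As in \S\ref{ramification}, the difference $\xi-\kappa\cup\gamma$ extends to $\cX_O$. It vanishes over $\Qb$, so $\xi=\kappa\cup\gamma$ by (\ref{base-change}). On the other hand, the image of $\xi$ in
\[ H^1\big(G_F,\ H^4(X_\Qb,\Lambda(3))/\mathrm{im}\,H^4_W(X_\Qb,\Lambda(3))\big) \]
is represented, up to sign, by $\sigma\mapsto\sigma\eta-\eta$ (see \cite[\S 9]{J}). Let $\overline H$ be the image of $H^4(X_\Qb,\Lambda(3))$ in unramified cohomology. The group $G_F$ acts trivially on $\overline H$, and $\sigma\eta-\eta$ maps to $0$ there. Hence $\kappa\otimes\gamma$ is the zero homomorphism $G_F\to\overline H$, and $\gamma$ vanishes in $H^4_\nr(X_\Qb,\Lambda(2))$. Proposition \ref{coniveau} now gives the bound.

{\em Step 3.} Given $m$, choose $f_1,\dots,f_m$ as in Step 1 whose vectors $(a_p)$ are linearly independent. They define a map $\zit^m\to CH^3(X_\Qb,1)$. By (\ref{residues}) and Step 2, there is a constant $c$ such that any element of $\zit^m$ whose image is divisible by $\ell^r$ is divisible by $\ell^{r-c}$, for all $r\geq c$. The kernel of
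\[ (\qit_\ell/\zit_\ell)^m\to CH^3(X_\Qb,1)\otimes\qit_\ell/\zit_\ell \]
is therefore killed by $\ell^c$, and the image has corank $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{3}]
Put $X=S\times S$, and suppose that $CH^3(\cX)/\ell$ is finite. Then $CH^3(\cX)/\ell^r$ is finite for each $r$, and it remains so when $U$ is shrunk. Each closed point $x\in U$ with prime residue field gives a graph of Frobenius $\Gamma_x$ in this finite group. For all but finitely many $x$, there is an $x'\neq x$ with $\Gamma_x=\Gamma_{x'}$. On restricting to a place over $x$, the cycle $\Gamma_{x'}$ disappears. So hypothesis \ref{h1} of Proposition \ref{criterion} holds with $Y=S$, $X'=X$ and $\lambda=1$. Hypothesis \ref{h2} holds for $V=X$ and the identity correspondence, by Lemma \ref{nonzero}.
\end{proof}

\section{Appendix}

Here we prove Proposition \ref{coniveau}. No assumption is made on the reduction of $V$ at $\ell$.

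\begin{proof}[Proof of Proposition \ref{coniveau}]
We work over $C$, trivialize the Tate twists, and normalize $|\ell|=\ell^{-1}$. We may assume that $V$ is connected, of dimension $m$. The map $h$ is the edge map of the Hodge--Tate spectral sequence \cite[Theorem 3.20, Proposition 3.23]{Sch2}. That is, for an affinoid open $T\subset V^{an}$, the form $h(\omega)|_T$ is the image of $\omega$ in
\[ H^4(T_{\text{pro\'et}},\hat\cO)=H^0(T,\Omega^4). \]
Any point of $V(C)$ has a neighborhood isomorphic to a polydisc. So we may take $T$ to be the generic fiber of the formal torus with ring $A=\cO_C\langle t_1^{\pm1},\dots,t_m^{\pm1}\rangle$. Restriction of forms from $V$ to $T$ is injective.

For $f\in A$ of Gauss norm $1$, let $A_f=A\langle f^{-1}\rangle$, and let $T_f=\{|f|=1\}\subset T$ be its generic fiber. The map $A\to A_f$ is an isometry. Adjoining all $\ell$-power roots of the $t_i$ gives an affinoid perfectoid cover of $T_f$ with group $\Sigma=\zit_\ell^m$ and ring
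\[ A_{f,\infty}=\widehat{\bigoplus}_b\,A_f\,t^b,\qquad b\in(\zit[1/\ell]\cap[0,1))^m. \]
By \cite[Lemmas 4.10, 5.5, 5.6]{Sch1}, the natural map
\[ H^4(\Sigma,A_{f,\infty})\to H^4(T_{f,\text{pro\'et}},\hat\cO^+) \]
has kernel and cokernel killed by the maximal ideal of $\cO_C$, and the same is true with coefficients mod $\ell^r$. The term $b=0$ is a direct summand on which $\Sigma$ acts trivially. It contributes $\bigwedge^4A_f^m$ to the cohomology, or $\bigwedge^4A_f^m/\ell^r$ with coefficients mod $\ell^r$. The cohomology of the complementary summand is killed by $\ell$. In particular, $H^0(T,\Omega^4)=(\bigwedge^4A^m)[1/\ell]$. Let $|\cdot|_T$ be the Gauss norm on this space.

The image of $\ell\omega$ in $H^4(T_{\text{pro\'et}},\hat\cO^+)$ lifts to a class $\psi\in H^4(\Sigma,A_{1,\infty})$. The component of $\psi$ with $b=0$ is $\ell\,h(\omega)|_T$. Suppose that $\omega$ vanishes mod $\ell^r$ on a dense Zariski open subset of $V$. The complement of this subset meets $T$ inside the zero set of a nonzero function $f$, which we scale to have Gauss norm $1$. Then $\omega$ vanishes mod $\ell^r$ on $T_f$, so $\ell\psi$ vanishes in $H^4(\Sigma,A_{f,\infty}/\ell^r)$. Taking the component with $b=0$ gives
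\[ \ell^2\,h(\omega)|_T\in\ell^r\,{\textstyle\bigwedge^4}A_f^m. \]
Since $A\to A_f$ is an isometry, $|\ell^2h(\omega)|_T\leq\ell^{-r}$. So the norm $\|\cdot\|=\ell^{-2}|\cdot|_T$ has the required property.
\end{proof}

\end{document}
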